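\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Pp}{\mathbb P}
\newcommand{\mm}{\mathfrak m}
\newcommand{\g}{\mathfrak g}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Boundedness of regular Fano varieties over imperfect fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a regular Fano variety of dimension $n$ over an arbitrary field of characteristic $p>0$, possibly geometrically non-reduced. We show that the multiplicity of $X_{\bar k}$ is the only obstruction to the boundedness of such varieties, and that it is unbounded whenever $n\geq 2$ and $p\leq n+1$.
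\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Smooth complex Fano varieties of a given dimension form a bounded family \cite{Nad91, Cam92, KMM92}. By generic smoothness, this bounds the generic fibers of all Mori fiber spaces with smooth total space and given relative dimension.

In positive characteristic, such a generic fiber is a regular Fano variety over an imperfect field $k$, and it can be geometrically non-reduced. In dimension one it is still a plane conic. For regular del Pezzo surfaces, Tanaka \cite{Tan24} proves that $-12K_X$ is very ample, bounds $K_X^2$ in terms of $[k:k^p]$, and shows that the geometrically integral ones are bounded. For singular surfaces, see \cite{BM23, BD26}. Recently, he showed that regular del Pezzo surfaces over arbitrary fields are not bounded \cite{Tan26}.

This paper determines, in every dimension, which classes of regular Fano varieties are bounded. Our assumptions are as follows.

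\medskip
\begin{quotation}
\noindent{\bf (Setting $\dagger$)} Let $X$ be a projective variety of dimension $n\geq1$ over a field $k$ of characteristic $p>0$, such that
\begin{enumerate}
\item $X$ is regular and $H^0(X,\Oo_X)=k$, and
\item $L:=\Oo_X(-K_X)$ is ample.
\end{enumerate}
\end{quotation}
\medskip

By (1), the scheme $X_{\bar k}$ is irreducible. We call the length $\lambda(X)$ of its generic local ring the \emph{geometric multiplicity} of $X$. Thus $\lambda(X)=1$ exactly when $X$ is geometrically reduced.

\begin{theorem}[Theorems \ref{thm: very ample}, \ref{thm: degree} \& \ref{thm: multiplicity}]\label{thm: 1}
There are constants $m(n)$, $v(n)$ and $e(n)$, depending only on $n$, such that in {\bf (Setting $\dagger$)}

(i) $-mK_X$ is very ample for every $m\geq m(n)$;

(ii) $\lambda(X)\leq(-K_X)^n\leq v(n)\lambda(X)$;

(iii) $\lambda(X)\leq[k:k^p]^{\lfloor e(n)/(p-1)\rfloor}$, and in particular $\lambda(X)=1$ if $p>e(n)+1$.
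\end{theorem}

\begin{theorem}[Theorem \ref{thm: bounded}]\label{thm: 2}
Fix $n$, and let $k$ and $p$ vary. A class of varieties as in {\bf (Setting $\dagger$)} is bounded if and only if $\lambda(X)$ is bounded on it. In particular, each of the following classes is bounded: the geometrically reduced varieties, those with $p>e(n)+1$, and those with $[k:k^p]$ at most a given number.
\end{theorem}

\begin{theorem}[Theorem \ref{thm: unbounded}]\label{thm: 3}
Let $n\geq2$ and $p\leq n+1$. There are varieties $X$ as in {\bf (Setting $\dagger$)}, of Picard number one and with $(X_{\bar k})_{\rm red}\cong\Pp^n$, for which $\lambda(X)$ and $(-K_X)^n$ are arbitrarily large.
\end{theorem}

So boundedness fails for regular Fano varieties in every positive characteristic. We do not decide whether $\lambda(X)$ is bounded for the finitely many primes $n+1<p\leq e(n)+1$.

The paper is organized as follows. Section \ref{sec: pre} fixes notation and recalls basic facts on Frobenius morphisms. Section \ref{sec: related} adapts some known results to our setting. In Section \ref{sec: embedding}, we bound the Seshadri constants of $L$ from below at all points of $X_{\bar k}$ and obtain Theorem \ref{thm: 1} (i). The main step there restricts a trace map to a subvariety, at a cost that is offset by the order of vanishing of its image. Section \ref{sec: bounded} compares multiplicities of divisors along chains of curves and completes the proofs of Theorems \ref{thm: 1} and \ref{thm: 2}. In Section \ref{sec: unbounded}, the examples of Theorem \ref{thm: 3} are built as quotients by rank one foliations.

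\section{Preliminary}\label{sec: pre}

\subsection{Notation and convention}\label{sec: notation}
A variety is an integral separated scheme of finite type over a field, and subvarieties are closed. Intersection numbers are taken over the ground field. We write $q=p^e$ with $e\geq1$, $F^e$ for the iterated absolute Frobenius morphism, and $I^{[q]}$ for the ideal generated by the $q$-th powers of the elements of $I$. A field $k$ is $F$-finite if $[k:k^p]<\infty$.

A class of projective varieties $X/k$ is \emph{bounded} if there is a projective morphism of schemes of finite type over $\mathbb Z$ which has every $X_{\bar k}$ as a geometric fiber.

In (Setting $\dagger$) we put $\bar X=X_{\bar k}$, and denote the pullbacks of $L$ again by $L$. The setting is preserved when $X$ is descended to a finitely generated subfield, and when $k$ is replaced by its separable closure. Neither operation affects $\lambda(X)$, $(-K_X)^n$, or the very ampleness of $L^m$. For statements about these, we may therefore assume that
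\begin{equation}\label{eq: field}
k \text{ is the separable closure of a finitely generated extension of } \mathbb F_p.
\end{equation}
Such a field is $F$-finite.

\subsection{Foliations and purely inseparable morphisms}
Let $\pi:V'\to V$ be a finite purely inseparable morphism of height one between normal varieties over an $F$-finite field. Then $\Omega_{V'/V}$ is locally free in codimension one, and
\begin{equation}\label{eq: Ekedahl}
\pi^*K_V\sim K_{V'}+(p-1)\det\Omega_{V'/V};
\end{equation}
see \cite{Eke87, PW22}. Suppose that $V'$ is smooth over a perfect field and that $\mathcal F\subset T_{V'}$ is a subbundle closed under brackets and $p$-th powers. Then the quotient $V=V'/\mathcal F$ is smooth, $\deg\pi=p^{\operatorname{rank}\mathcal F}$, and $\Omega_{V'/V}\cong\mathcal F^\vee$ \cite{Eke87}.

\subsection{Frobenius powers and Seshadri constants}

\begin{lemma}\label{lem: powers}
Let $(R,\mm)$ be a Noetherian local ring of characteristic $p$ and dimension at most $n$, where $n\geq1$. Assume that $R$ is regular or that $R/\mm$ is infinite. Then for $q\gg0$ and all $l\geq0$,
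\[
\mm^{(l+n)q}\subset(\mm^l)^{[q]}.
\]
\end{lemma}
\begin{proof}
The ideal $\mm$ has a reduction $J=(y_1,\dots,y_n)$. So $\mm^{j+q}\subset J^j$ for all $j$, once $q$ is large. A monomial $y^\alpha$ of degree $(l+n-1)q$ has $\sum\lfloor\alpha_i/q\rfloor>l-1$, and hence lies in $(J^l)^{[q]}$.
\end{proof}

Let $Y$ be a projective scheme over an algebraically closed field, $L$ an ample line bundle, and $x\in Y$ a closed point. The Seshadri constant $\varepsilon(L,x)$ is the infimum of $(L\cdot\Gamma)/\operatorname{mult}_x\Gamma$ over the integral curves $\Gamma\ni x$. The next lemma follows the comparison of ordinary and Frobenius jets in \cite{MS14}. We need it for non-reduced schemes.

\begin{lemma}\label{lem: jets}
Assume $\dim Y\leq n$. Let $x,y\in Y$ be closed points, possibly equal, with Seshadri constants at least $\varepsilon>0$, and let $t>2(n+1)/\varepsilon$. For $q\gg0$ and all integers $M\geq tq$, the restriction map
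\[
H^0(Y,L^M)\to L^M\otimes\Oo_Y/(\mm_x\mm_y)^{[q]}
\]
is surjective.
\end{lemma}
\begin{proof}
Let $E$ be the exceptional divisor of the blow-up of $\mm_x\mm_y$. Then $L-\frac\varepsilon2E$ is nef, so $L-\eta E$ is ample for $0<\eta<\varepsilon/2$. Choose such an $\eta\in\mathbb Q$ with $t\eta>n+1$. By Serre vanishing on the blow-up,
\[
H^1\bigl(Y,L^M\otimes(\mm_x\mm_y)^{\lfloor\eta M\rfloor}\bigr)=0\qquad\text{for }M\gg0.
\]
Since $\lfloor\eta M\rfloor\geq(n+1)q$, we conclude by Lemma \ref{lem: powers}.
\end{proof}

\subsection{Trace maps and base change}\label{sec: trace}
Let $X$ be as in (Setting $\dagger$), with $k$ $F$-finite. As $X$ is regular, $F^e$ is finite and flat. Duality gives $(F^e_*L^j)^\vee\cong F^e_*L^{q-1-j}$ and a surjective trace map
\[
T_e:F^e_*L^{q-1}\to\Oo_X.
\]
The ring $B=F^e_*k\otimes_k\bar k$ is Artinian and local. Let $\mathfrak n$ be its maximal ideal. The pullback $\mathcal E_j=(F^e_*L^j)\otimes_k\bar k$ to $\bar X$ is a sheaf of $B$-modules, and $g\otimes a\mapsto g\otimes a^q$ induces an $\Oo_{\bar X}$-linear isomorphism
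\begin{equation}\label{eq: reduction}
\mathcal E_j/\mathfrak n\mathcal E_j\cong F^e_*(L^j|_{\bar X}).
\end{equation}
The resulting map $H^0(\bar X,\mathcal E_j)\to H^0(\bar X,L^j)$ is surjective, because $\bar k$ is perfect.

\section{Some related results and immediate consequences}\label{sec: related}

\subsection{Chains of curves of small degree}

\begin{theorem}[{\cite[Theorem IV.4.16]{Kol96}}]\label{thm: quotient}
Let $Z$ be a normal proper variety of dimension $n$ over an algebraically closed field, with a proper family of connected closed subsets. Call two points equivalent if they are joined by a chain of members. There are a dense open subset $Z^0\subset Z$ and a proper surjective morphism $Z^0\to T$ whose fibers are equivalence classes. Any two points of a fiber are joined by a chain of at most $2^n$ members.
\end{theorem}

The following is the argument of \cite{Cam92, KMM92}, with the deformation theory carried out on a smooth total space.

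\begin{proposition}\label{prop: chain}
In {\bf (Setting $\dagger$)}, assume \eqref{eq: field}. Any two closed points of $\bar X$ are joined by a chain of at most $(n+1)2^n$ integral curves of $L$-degree at most $n+1$.
\end{proposition}
\begin{proof}
Put $Y=\bar X_{\rm red}$. Descend $X$ to a finitely generated field, spread it out over $\mathbb F_p$, and base change to $\bar k$. This exhibits $\bar X$ as a closed fiber of a flat projective morphism $\mathcal X\to S$ of smooth $\bar k$-varieties, with $S$ affine and $-K_{\mathcal X}|_{\bar X}=L$. Let $N=\dim\mathcal X$. A connected complete curve in $\mathcal X$ that meets $Y$ lies in $Y$. Hence, for a smooth projective pointed curve $(C,c)$ and a morphism $f:C\to Y$, Mori's estimate on $\mathcal X$ gives
\begin{equation}\label{eq: Mori}
\dim_{[f]}\operatorname{Hom}(C,Y;f|_c)\geq\deg f^*L-Ng(C).
\end{equation}

Call two points of $Y$ equivalent if they are joined by a chain of curves of degree at most $n+1$. Then every rational curve lies in one equivalence class. Indeed, suppose that its degree is at least $n+2$. Fixing a second point lowers the dimension in \eqref{eq: Mori} by at most $\dim Y=n$. So by bend and break \cite[Proposition 3.2]{Deb01}, any two of its points are joined by a chain of rational curves of smaller degree, and we conclude by induction on the degree.

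Since $X$ is normal and $\bar k/k$ is purely inseparable, the normalization $Z\to Y$ is a universal homeomorphism. Apply Theorem \ref{thm: quotient} to the preimages of the supports of the connected effective $1$-cycles of degree at most $n+1$ on $Y$. It suffices to show that $T$ is a point.

Suppose not. Take a nonconstant function on an affine open subset of $T$, pull it back, and raise it to a large $p$-power. We get an open subset $U\subset Y$ which is a union of equivalence classes, and a nonconstant $h\in H^0(U,\Oo_Y)$. Choose $j>0$ such that the ideal of denominators of $h$, twisted by $L^j$, is globally generated. Then
\[
\deg(h\circ f)\leq j\deg f^*L\qquad\text{whenever } f:C\to Y\text{ meets }U.
\]
Choose $(C,c,f)$ with $f(c)\in U$ and $u=h\circ f$ nonconstant. Composing with Frobenius, we may assume $\deg u>jNg(C)$. Among all $f$ with $f(c)\in U$ and $h\circ f=u$, take one of minimal degree.

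By \eqref{eq: Mori}, $f$ moves in a nonconstant family that fixes $f(c)$. This gives a rational map $C\times D\dashrightarrow Y$, with $D$ a smooth projective curve. Resolve it by point blow-ups to a morphism $\Phi:\Sigma\to Y$. The fiber of $\Sigma\to C$ over $c$ is connected, and consists of a curve contracted to $f(c)$ and of rational curves. So it is mapped into $U$. By properness, $h\circ\Phi$ is regular over a neighborhood of $c$. It is therefore pulled back from $C$, and equals $u$.

By the rigidity lemma, $C\times D\dashrightarrow Y$ is undefined at some point $(c,d)$. The restriction $f'$ of $\Phi$ to the strict transform of $C\times\{d\}$ then has smaller degree than $f$. But $f'(c)\in U$ and $h\circ f'=u$, a contradiction.
\end{proof}

\subsection{Canonical divisors under Frobenius base change}
The next result comes from \cite{PW22, Tan21, JW21}. We recall the argument.

\begin{proposition}\label{prop: conductor}
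Let $V$ be a normal projective variety over an $F$-finite field $k=H^0(V,\Oo_V)$. Let $k'=k^{1/p}$, and let $V'$ be the normalization of $(V_{k'})_{\rm red}$, with its morphism $\pi:V'\to V$. Then $H^0(V',\Oo_{V'})=k'$ and
\[
\pi^*K_V\sim K_{V'}+(p-1)C
\]
for a Weil divisor $C\geq0$, which is nonzero if $V$ is not geometrically reduced.
\end{proposition}
\begin{proof}
The first claim follows from $K(V')\subset K(V)^{1/p}$. The map $\Omega_{k'/k}\otimes\Oo_{V'}\to\Omega_{V'/V}$ is generically surjective, so $\det\Omega_{V'/V}\sim C\geq0$, and \eqref{eq: Ekedahl} gives the formula.

Suppose $C=0$. Then the maximal minors of this map are constants. Hence the $K(V)$-derivations of $K(V')$ are spanned by the extensions of a $k'$-subspace $\mathfrak d\subset\operatorname{Der}_k(k')$, which is closed under brackets and $p$-th powers. An element of $k'$ killed by $\mathfrak d$ lies in $K(V)\cap k'=k$. By Jacobson's correspondence, $\mathfrak d=\operatorname{Der}_k(k')$. Thus $[K(V'):K(V)]=[k':k]$, and $V$ is geometrically reduced.
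\end{proof}

\subsection{A boundedness criterion}
Chow varieties do not record non-reduced structures, so we use the following substitute.

\begin{proposition}\label{prop: criterion}
Fix $n$, $m$ and $D$. The varieties in {\bf (Setting $\dagger$)} for which $H=-mK_X$ is very ample and $H^n=D$ form a bounded class.
\end{proposition}
\begin{proof}
A general linear projection $\pi:\bar X\to\Pp^n$ is finite of degree $D$. It is flat, since $\bar X$ is Cohen--Macaulay. Put $\mathcal A=\pi_*\Oo_{\bar X}$. Each fiber of $\mathcal A$ is a $D$-dimensional algebra generated by the affine coordinates, so it is spanned by monomials of degree less than $D$. Hence $\mathcal A(D-1)$ is globally generated, and $D+n$ general sections generate it.

The duality $\mathcal A^\vee\cong\pi_*\Oo_{\bar X}(K_X+(n+1)H)$ gives
\[
-2\deg\mathcal A=(K_X+(n+1)H)\cdot H^{n-1}\geq0.
\]
So $\mathcal A(D-1)$ is pulled back from a fixed Grassmannian by a morphism of degree at most $D(D-1)$. Such morphisms are parametrized by a scheme of finite type over $\mathbb Z$. The commutative algebra structures on the corresponding bundles $\mathcal A$ are parametrized by a scheme of finite type over that one, and $\bar X=\operatorname{Spec}_{\Pp^n}\mathcal A$.
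\end{proof}

\section{Anticanonical embeddings}\label{sec: embedding}

\subsection{Setting}\label{sec: setting1}
Let $Y$ be a projective scheme of dimension $n\geq1$ over an algebraically closed field of characteristic $p$. Let $L$ be an ample line bundle, $x\in Y$ a closed point with ideal $\mm$, and $c\geq1$ a real number. We consider the following condition.

\medskip
\begin{quotation}
\noindent $({\rm H}_c)$ For every subvariety $W\ni x$ of $Y$, there are infinitely many $q=p^e$ admitting an integer $a\leq cq$ and a nonzero $\Oo_Y$-linear map $F^e_*L^{-a}\to\Oo_W$.
\end{quotation}
\medskip

For a subvariety $W\ni x$ of positive dimension, put
\[
\tau(W)=\sup\{\,j/m\mid m\geq1,\ H^0(W,L^m\otimes\mm^j\Oo_W)\neq0\,\}.
\]
If $W$ is smooth at $x$, counting sections gives $\tau(W)\geq1$. If $W$ is a curve, then $\tau(W)\leq(L\cdot W)/\operatorname{mult}_xW$.

Define constants recursively by
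\[
B_d=2\prod_{i=1}^{d-1}\bigl((d+5)C_i\bigr),\qquad C_d=2(d+1)B_d+2\qquad(d\geq1).
\]
We shall prove the following statement by induction on $d$.

\medskip
\begin{quotation}
\noindent $({\rm S}_d)$ Let $W$ be a projective variety of dimension $d$, not necessarily normal, with an ample line bundle $L$. Let $\varphi:F^e_*L^{-a}\to\Oo_W$ be a nonzero $\Oo_W$-linear map, where $a\leq c(q-1)$ and $c\geq1$. Then $h^0(W,L^m\otimes\im\varphi)\geq2$ for some $1\leq m\leq C_dc$.
\end{quotation}
\medskip

The induction on subvarieties is in the spirit of \cite{AS95}, and the restriction of $p^{-e}$-linear maps is a form of $F$-adjunction \cite{Sch09}. The induction closes because the bound in $({\rm S}_d)$ is linear in $c$.

\subsection{Restricting maps to subvarieties}

\begin{lemma}\label{lem: flag}
Let $W\ni x$ be a subvariety and $s>0$. Assume that $\tau(W')>s$ for all subvarieties $W'\supsetneq W$ of $Y$. Then there are closed subschemes
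\[
Y=Z_0\supset Z_1\supset\dots\supset Z_r\supset W
\]
such that $W$ is an irreducible component of $Z_r$, and $Z_i$ is the zero scheme of a section $f_i\in H^0(Z_{i-1},L^{m_i})$, $m_i\geq1$, whose germ at $x$ lies in $\mm^{\lceil sm_i\rceil}$.
\end{lemma}
\begin{proof}
Suppose that $Z=Z_{i-1}$ has been constructed and that $W$ is not a component of it. Let $W_1,\dots,W_u$ be the components of $Z$ containing $W$. By assumption, there are integers $m\geq1$ and $a>sm$, and nonzero sections $g_j\in H^0(W_j,L^m\otimes\mm^a\Oo_{W_j})$.

Let $\mathcal J_j\subset\Oo_{Z_{\rm red}}$ be the ideal of the union of $W$ and of all components of $Z$ other than $W_j$. It is an $\Oo_{W_j}$-module. For $b\gg0$, choose $h_j\in H^0(\mathcal J_j\otimes L^b)$ not vanishing identically on $W_j$. Fix $l$ with $la\geq s(b+lm)$. The section
\[
f'=\sum_jh_jg_j^l\in H^0(Z_{\rm red},L^{b+lm})
\]
lies in $\mm^{la}$ at $x$. It vanishes on $W$, but not identically on any $W_j$.

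For $q_1=p^{e_1}\gg0$, the $q_1$-th powers of local lifts of $f'$ glue to a section $f_i$ on $Z$, with the required order at $x$. The dimension of the local ring at the generic point of $W$ drops from $Z_{i-1}$ to $Z_i$, so the process stops.
\end{proof}

\begin{proposition}\label{prop: step}
Assume $({\rm H}_c)$ and $({\rm S}_d)$. Let $W\ni x$ be a subvariety of dimension $d$, and let $0<s\leq1/c$. If $\tau(W')>s$ for all subvarieties $W'\supsetneq W$, then
\[
\tau(W)\geq\frac{s}{(n+4)C_d}.
\]
\end{proposition}
\begin{proof}
Take $Z_i$ and $f_i$ as in Lemma \ref{lem: flag}, and let $I$ be the ideal of $W$ in $Z_r$. Choose $b,\ell\geq1$ such that $I\otimes L^b$ is generated by global sections $h_1,\dots,h_u$, and $I^\ell$ vanishes at the generic point of $W$. These data do not depend on $q$. By $({\rm H}_c)$, take a large $q$ and a nonzero map $\psi_0:F^e_*L^{-a_0}\to\Oo_W$ with $a_0\leq cq$.

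\smallskip
{\bf Step 1.} We turn $\psi_0$ into a map defined on $W$.

Suppose that a nonzero map $\psi_{i-1}:F^e_*(L^{-a_{i-1}}|_{Z_{i-1}})\to\Oo_W$ is given. Since $f_i$ vanishes on $W$, we have $\psi_{i-1}(f_i^q\,\cdot)=0$. So there is a largest $\beta_i<q$ with $\psi_{i-1}(f_i^{\beta_i}\,\cdot)\neq0$. By maximality, this map kills the multiples of $f_i$. It therefore induces a nonzero map
\[
\psi_i:F^e_*(L^{-a_i}|_{Z_i})\to\Oo_W,\qquad a_i=a_{i-1}+\beta_im_i.
\]

If $h$ is a monomial of degree $\ell$ in the $h_j$, then $\psi_r(h\,\cdot)$ vanishes at the generic point of $W$, and hence is zero. Take a monomial $h$ of maximal degree with $\psi_r(h\,\cdot)\neq0$. This map kills $I$, so it induces a nonzero map
\[
\varphi:F^e_*(L^{-a}|_W)\to\Oo_W,\qquad a\leq a_r+b\ell.
\]
Put $\kappa=\frac1q\sum\beta_im_i$ and $c'=c+\kappa+1$. Since $\kappa\leq\sum m_i$ and $q$ is large,
\[
a\leq(c+\kappa)q+b\ell\leq c'(q-1).
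\]

\smallskip
{\bf Step 2.} We show that $\im\varphi\subset\mm^l\Oo_W$, where $l=\max\{0,\lfloor s\kappa\rfloor-n\}$.

We may assume $l>0$. Trivialize $L$ near $x$, and lift each $f_i$ to an element $\tilde f_i\in\mm^{\lceil sm_i\rceil}\Oo_{Y,x}$. By construction, every element of $(\im\varphi)_x$ is the value of $\psi_0$ at a multiple of $\prod\tilde f_i^{\beta_i}$. By Lemma \ref{lem: powers}, this product lies in $\mm^{(l+n)q}\subset(\mm^l)^{[q]}$. The claim follows from the $\Oo_Y$-linearity of $\psi_0$.

\smallskip
{\bf Step 3.} By $({\rm S}_d)$, the sheaf $L^m\otimes\im\varphi$ has two independent sections for some $1\leq m\leq C_dc'$. So $L^m|_W$ has a nonzero section lying in $\mm^j\Oo_W$, where $j=\max\{1,l\}$. We have $s(c+1)\leq2$ and $s\kappa<l+n+1$, so $sc'\leq(n+4)j$. Therefore
\[
\tau(W)\geq\frac jm\geq\frac{j}{C_dc'}\geq\frac{s}{(n+4)C_d}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop: seshadri}
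The statement $({\rm S}_d)$ holds for all $d\geq1$. Moreover, $({\rm H}_c)$ implies
\[
\varepsilon(L,x)\geq\frac1{A_nc},\qquad\text{where } A_n=(n+5)C_nB_n.
\]
\end{proposition}
\begin{proof}
Assume $({\rm S}_i)$ for $i<d$, and let $W$ and $\varphi$ be as in $({\rm S}_d)$. Choose a smooth point $x\in W$ at which $\varphi$ is surjective. The iterates
\[
\varphi^j:F^{ej}_*L^{-a_j}\to\Oo_W,\qquad a_j=a\,\frac{q^j-1}{q-1}\leq cq^j,
\]
are surjective at $x$, and their images lie in $\im\varphi$. In particular, $(W,L,x)$ satisfies $({\rm H}_c)$.

Put $s_d=1/(2c)$ and $s_i=s_{i+1}/((d+5)C_i)$ for $i<d$. We have $\tau(W)\geq1>s_d$. By Proposition \ref{prop: step} with $Y=W$ and descending induction on $i$, every $i$-dimensional subvariety through $x$ has $\tau>s_i$. For $i=1$ this gives $\varepsilon(L,x)\geq1/(B_dc)$.

Let $m$ be the least integer with $m-c>2(d+1)B_dc$. Then $m\leq C_dc$. By Lemma \ref{lem: jets}, for $j\gg0$ the sections of $L^{q^jm-a_j}$ surject onto the quotient by $(\mm^2)^{[q^j]}$. Their images under $\varphi^j\otimes L^m$ are sections of $L^m\otimes\im\varphi$, and they surject onto $L^m\otimes\Oo_W/\mm^2$. This proves $({\rm S}_d)$.

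For the last claim, put $s_{n+1}=1/(2c)$ and $s_i=s_{i+1}/((n+5)C_i)$. Run the same descending induction on $Y$, starting with $i=n$, where the hypothesis on $W'$ is empty. It ends with $s_1=1/(A_nc)$.
\end{proof}

\subsection{Very ampleness}

\begin{theorem}\label{thm: very ample}
In {\bf (Setting $\dagger$)}, $-mK_X$ is very ample for all $m\geq m(n):=2(n+1)A_n+1$.
\end{theorem}
\begin{proof}
Assume \eqref{eq: field}, and use the notation of Section \ref{sec: trace}. Let $W\subset\bar X$ be a subvariety. For every $e$, the trace $T_e$ induces a surjection $\psi:\mathcal E_{q-1}\to\Oo_W$. Since $\mathfrak n$ is nilpotent, there is a largest $j$ such that $\psi(b\,\cdot)\neq0$ for some $b\in\mathfrak n^j$. This map kills $\mathfrak n\mathcal E_{q-1}$. By \eqref{eq: reduction}, it induces a nonzero map $F^e_*(L^{q-1}|_{\bar X})\to\Oo_W$.

Thus $({\rm H}_1)$ holds at every closed point $x\in\bar X$. By Proposition \ref{prop: seshadri}, $\varepsilon(L,x)\geq1/A_n$.

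Let $x,y\in\bar X$ be closed points, possibly equal, and put $M=qm+q-1$ with $q\gg0$. By Lemma \ref{lem: jets} and \eqref{eq: reduction}, the $B$-linear map
\[
H^0(\bar X,\mathcal E_M)\to\mathcal E_M/\mm_x\mm_y\mathcal E_M
\]
is surjective modulo $\mathfrak n$, hence surjective. As $T_e\otimes L^m$ maps $\mathcal E_M$ onto $L^m$, the sections of $L^m$ surject onto $L^m\otimes\Oo_{\bar X}/\mm_x\mm_y$. So $L^m$ separates points and tangent vectors on $\bar X$.
\end{proof}

\section{Fano varieties with bounded geometric multiplicity}\label{sec: bounded}

\subsection{Setting}
Let $X$ be as in (Setting $\dagger$), and put $m=m(n)$. For a nonzero section $g\in H^0(X,L^j)$ with $j\geq1$, and a subvariety $V\subset X$, let $\mu_V(g)=\frac1j\ord_V(g)$. Here the order is taken in the regular local ring at the generic point of $V$. By the Zariski--Nagata theorem, $\mu_V(g)\leq\mu_x(g)$ for every closed point $x\in V$.

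\subsection{The anticanonical degree}

\begin{lemma}\label{lem: propagation}
Assume \eqref{eq: field}. Let $C\subset X$ be the image of an integral curve $\Gamma\subset\bar X$ with $L\cdot\Gamma\leq n+1$, and let $x\in C$ be a closed point. Then
\[
\mu_x(g)+1\leq R\,(\mu_C(g)+1),\qquad\text{where } R=(n+1)(nm+2)+1.
\]
\end{lemma}
\begin{proof}
Put $t=1/(\mu_C(g)+1)$ and $\nu=\lfloor tq/j\rfloor$, with $q\gg0$. Since $\ord_C(g^\nu)<q$, the section $g^\nu$ of the vector bundle $\mathcal V=F^e_*L^{\nu j}$ is nonzero in the fiber at the generic point of $C$.

Let $b=nm+1$. As $\nu j\leq q$, Serre vanishing shows that
\[
\mathcal V^\vee\otimes L^b\cong F^e_*L^{q-1-\nu j+qb}
\]
is $0$-regular with respect to the very ample line bundle $L^m$. Hence it is globally generated (compare \cite{Kee08}). So there is a map $\psi:\mathcal V\to L^b$ such that $\sigma=\psi(g^\nu)\in H^0(X,L^b)$ does not vanish identically on $C$.

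By Lemma \ref{lem: powers}, $\ord_x\sigma\geq\lfloor\nu j\mu_x(g)/q\rfloor-n$. Pulling $\sigma$ back to the normalization of $\Gamma$ shows that $\ord_x\sigma\leq b(n+1)$. Letting $q\to\infty$, we obtain $t\mu_x(g)\leq(n+1)(b+1)=R-1$.
\end{proof}

\begin{theorem}\label{thm: degree}
We have $\lambda(X)\leq(-K_X)^n\leq v(n)\lambda(X)$, where $v(n)=R^{n(n+1)2^n}$.
\end{theorem}
\begin{proof}
Assume \eqref{eq: field}. Put $Y=\bar X_{\rm red}$, $d=(L^n\cdot Y)$ and $\lambda=\lambda(X)$. Then $(-K_X)^n=\lambda d$ and $d\geq1$, so we must bound $d$ from above.

We first find a closed point of degree at most $\lambda$. On a dense open subset, $\Oo_{\bar X}$ has a filtration with $\lambda$ quotients, each isomorphic to $\Oo_Y$. Embed $X$ by $L^m$. Since $k$ is infinite, there is a linear subspace $\Lambda$ of codimension $n$, defined over $k$, which meets $Y$ transversally at smooth points of this open subset. Then $\bar X\cap\Lambda$ has length at most $\lambda$ at each of its points. As $k$ is separably closed, a point $x\in X\cap\Lambda$ has only one preimage in $\bar X$. Hence $[k(x):k]\leq\lambda$.

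Now
\[
h^0(X,L^j)=\lambda d\,\frac{j^n}{n!}+O(j^{n-1}),\qquad \dim_k\Oo_{X,x}/\mm_x^a\leq\lambda\binom{a+n-1}{n}.
\]
So for every $\mu<d^{1/n}$, some power of $L$ has a nonzero section $g$ with $\mu_x(g)\geq\mu$.

By Proposition \ref{prop: chain}, we can join $x$ to a point where $g$ does not vanish by at most $(n+1)2^n$ curves as in Lemma \ref{lem: propagation}. Applying the lemma along the chain gives $\mu+1\leq R^{(n+1)2^n}$. Hence $d\leq v(n)$.
\end{proof}

\subsection{Boundedness}

\begin{theorem}\label{thm: multiplicity}
Put $e(n)=(n+1)m^nv(n)$. Then $\lambda(X)\leq[k:k^p]^{\lfloor e(n)/(p-1)\rfloor}$.
\end{theorem}
\begin{proof}
If $[k:k^p]$ is infinite, only the case of exponent zero needs proof, and then we may descend to a finitely generated field. So assume that $k$ is $F$-finite.

Let $k_i=k^{1/p^i}$, and let $X_i$ be the normalization of $(X_{k_i})_{\rm red}$. For $i\gg0$, the base change of $X_i$ from $k_i$ to $\bar k$ is the normalization $Z$ of $\bar X_{\rm red}$. Let $r$ be the least index such that $X_r$ is geometrically reduced over $k_r$. Then $\lambda(X)$ is the length of $K(X)\otimes_kk_r$, so $\lambda(X)\leq[k:k^p]^r$.

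Apply Proposition \ref{prop: conductor} to each $X_i$ and pull back to $Z$. This gives
\begin{equation}\label{eq: conductor}
-K_Z\sim L+(p-1)\sum_iD_i,
\end{equation}
where the $D_i$ are effective Weil divisors and $D_0,\dots,D_{r-1}$ are nonzero.

Let $H$ be the pullback of $-mK_X$ to $Z$. The preimage in $Z$ of a general linear curve section of $\bar X_{\rm red}$ is an integral curve in the smooth locus of $Z$. By adjunction, $(K_Z+(n-1)H)\cdot H^{n-1}\geq-2$. Together with Theorem \ref{thm: degree}, this yields
\[
(p-1)r\leq-K_Z\cdot H^{n-1}\leq(n+1)H^n\leq e(n).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm: bounded}
A class of $n$-dimensional varieties as in {\bf (Setting $\dagger$)} is bounded if and only if $\lambda(X)$ is bounded on it.
\end{theorem}
\begin{proof}
If $\lambda(X)$ is bounded, apply Theorem \ref{thm: very ample}, Theorem \ref{thm: degree} and Proposition \ref{prop: criterion}. Conversely, the degrees of the fibers of a projective family over a Noetherian base take finitely many values, and $\lambda(X)$ is at most the degree of $\bar X$.
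\end{proof}

The special cases in Theorem \ref{thm: 2} now follow from Theorem \ref{thm: multiplicity}.

\section{Fano varieties with unbounded geometric multiplicity}\label{sec: unbounded}

\subsection{Setting}
Let $n\geq2$, $p\leq n+1$ and $l\geq1$, and put $\mathbb F=\overline{\mathbb F}_p$. We divide a product by a rank one foliation whose direction varies with a point of $\Pp^n$. Quotients of this kind, with commuting vector fields on an abelian variety, appear in \cite{MB81, RS22, GLZ25}. Here the vector fields do not commute, so a fixed number of them can generate an arbitrarily large restricted Lie algebra.

Let $\g$ be the Lie algebra over $\mathbb F$ with basis $a_0,\dots,a_n,z_1,\dots,z_l$, and with one more basis element $b$ if $p=2$. The only nonzero brackets of basis elements are $[a_0,a_1]=-[a_1,a_0]=z_1$. Put
\[
a_i^{[p]}=0,\qquad z_j^{[p]}=z_{j+1}\ \ (j<l),\qquad z_l^{[p]}=0,\qquad b^{[2]}=z_1.
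\]
All of these values are central, and $(\operatorname{ad}y)^2=0$ for every $y\in\g$. By Jacobson's criterion \cite[Chapter V, \S7]{Jac62}, they define a restricted structure on $\g$.

Let $x_0,\dots,x_n$ be the coordinates of $\Pp^n$. Define an element $\delta\in\g\otimes\mathbb F[x_0,\dots,x_n]$, homogeneous of degree $w$, as follows.

\medskip
{\bf Case (a).} If $p>2$, let $w=1$ and $\delta=\sum x_ia_i$.

{\bf Case (b).} If $p=2$, let $w=2$ and $\delta=\sum x_i^2a_i+x_0x_1b$.
\medskip

In both cases $\delta^{[p]}=0$. In Case (a), this follows from Jacobson's formula, since brackets of length $p\geq3$ vanish. In Case (b), we have $\delta^{[2]}=x_0^2x_1^2([a_0,a_1]+b^{[2]})=0$. Moreover, the coefficients of $\delta$ generate $\g$ as a restricted Lie algebra.

\subsection{The examples}

\begin{theorem}\label{thm: unbounded}
There is a variety $X$ as in {\bf (Setting $\dagger$)}, of Picard number one, such that $\bar X_{\rm red}\cong\Pp^n$ and
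\[
\lambda(X)=p^{\dim\g-1},\qquad(-K_X)^n=\bigl(n+1-(p-1)w\bigr)^n\,p^{\dim\g-1}.
\]
Both numbers tend to infinity with $l$.
\end{theorem}
\begin{proof}
Embed $\g$ as a restricted subalgebra of some $\mathfrak{gl}_M$, by its action on its restricted enveloping algebra. A basis of $\g$ then gives left invariant vector fields on $G={\rm GL}_M$ which are independent at every point. They span a smooth foliation. Let $S$ be the quotient of $G$ by it, and put $K=\mathbb F(G)$ and $k=\mathbb F(S)$. Then $k=K^\g$ and $[K:k]=p^{\dim\g}$.

The coefficients of $\delta$ have no common zero, so $\delta$ defines a subbundle
\[
\mathcal F\cong\Oo_{\Pp^n}(-w)\subset T_{G\times\Pp^n}.
\]
It is closed under $p$-th powers because $\delta^{[p]}=0$, and under brackets because it has rank one. So $(G\times\Pp^n)/\mathcal F$ is smooth, and it is finite over $S\times\Pp^n$. Let $X$ be its generic fiber over $S$. Then $X$ is a regular projective variety over $k$, and there are finite surjective morphisms
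\[
\Pp^n_K\xrightarrow{\ \pi\ }X\longrightarrow\Pp^n_k,\qquad\deg\pi=p.
\]
In particular, $X$ has Picard number one.

A global function on $X$ is an element of $K$ killed by $\delta$. It is then killed by each coefficient of $\delta$, and hence by $\g$. Thus $H^0(X,\Oo_X)=k$. By \eqref{eq: Ekedahl},
\[
\pi^*\Oo_X(-K_X)\cong\Oo_{\Pp^n_K}\bigl(n+1-(p-1)w\bigr).
\]
This is ample, since $p\leq n+1$ in Case (a) and $n\geq2$ in Case (b). Taking its degree over $k$ and dividing by $\deg\pi$ gives the formula for $(-K_X)^n$.

Finally, the embedding $K\subset\bar k$ gives a section of $\bar X\to\Pp^n_{\bar k}$. Since $\bar X$ is irreducible, this section identifies $\Pp^n_{\bar k}$ with $\bar X_{\rm red}$. So $\lambda(X)$ is the degree of $X\to\Pp^n_k$, which is $p^{\dim\g-1}$.
\end{proof}

\begin{remark}
For $\bar X_{\rm red}\cong\Pp^n$, the range $p\leq n+1$ is optimal. Indeed, if $\lambda(X)>1$, then \eqref{eq: conductor} gives $n+1\geq1+(p-1)$.
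\end{remark}

\end{document}
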